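\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Diff}{Diff}
\newcommand{\dlog}{d\log}
\newcommand{\cO}{\mathcal O}

\begin{document}

\title{Wahl's vanishing theorem for threefold singularities in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 14B05, 14G17; Secondary 14F10, 14F17, 14E30.}
\keywords{Wahl's vanishing theorems, logarithmic extension theorem, log canonical threefolds, log del Pezzo pairs, liftability.}

\begin{abstract}
Let $(X,B)$ be a log canonical threefold pair over an algebraically closed field of characteristic $p$. We prove the analogue of Wahl's vanishing theorem D on a log resolution of $(X,B)$, for one-forms when $p>13$ and for forms of every degree when $p>41$. In particular the logarithmic extension theorem holds in these characteristics. For each excluded prime we construct a canonical hypersurface singularity on which extension fails, so the bad primes in dimension three are completely determined. We also show that log del Pezzo pairs with standard coefficients are log liftable for $p>13$, and that this fails for $p=7,11,13$.
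\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

Let $k$ be an algebraically closed field of characteristic $p>0$. Among the vanishing theorems of Wahl \cite{Wa} is the following one, in which $E$ is the exceptional divisor and $S_{\tilde X}=\Theta_{\tilde X}(-\log E)$.

\medskip
\noindent{\bf Theorem D.} {\it Let $\tilde X$ be the minimal resolution of a rational double point. If $p$ is a good prime for its root system, for instance if $p>5$, then $H^1_E(S_{\tilde X}(E))=0$.}
\medskip

Hirokado \cite{Hi} computed this group at the bad primes $2,3,5$, with three-dimensional canonical singularities in mind. Here $S_{\tilde X}(E)\cong\Omega^1_{\tilde X}(\log E)$, so the vanishing implies that one-forms on the smooth locus extend to $\tilde X$ with logarithmic poles. In characteristic zero, forms of every degree extend in this way on log canonical varieties of any dimension \cite{GKKP}. In characteristic $p>5$ the same is true for log canonical surfaces, by Graf \cite{Gr}.

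For threefolds, extension of one-forms was proved for $p>41$, first for terminal singularities \cite{KTT2} and then for klt singularities by Kawakami and Sato \cite{KS}. Kawakami \cite{Ka2,Ka3} has treated $F$-pure singularities. These results leave open two-forms on klt threefolds, the log canonical case, and the question of which primes are actually bad. This article settles all three.

The main theorems are the following. Log resolutions are understood to be projective, with divisorial exceptional locus.

\medskip
\noindent{\bf Theorem~\ref{thm:main}.} {\it Let $f:\tilde X\to X$ be a log resolution of a three-dimensional log canonical pair $(X,B)$, with reduced exceptional divisor $E$. Put $D=E+f_*^{-1}\lfloor B\rfloor$. Then
$$H^1_E(\tilde X,\Omega^i_{\tilde X}(\log D))=0$$
in each of the following cases:
\begin{itemize}
\item[{\rm i)}] $i\le 1$ and $p>13$;
\item[{\rm ii)}] $i$ is arbitrary and $p>41$.
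\end{itemize}}

\medskip
\noindent{\bf Theorem~\ref{thm:examples}.} {\it
\begin{itemize}
\item[{\rm i)}] For every prime $p\le 13$ there is a hypersurface in $\mathbf A^4_k$ with canonical singularities on which logarithmic extension fails for one-forms.
\item[{\rm ii)}] For every prime $p\le 41$ there is one on which it fails for two-forms.
\end{itemize}}
\medskip

For $B=0$ and $i=2$ the vanishing reads $H^1_E(S_{\tilde X}(K_{\tilde X}+E))=0$, which is Theorem~D one dimension higher.

\begin{corollary}\label{cor:ext}
In cases {\rm i)} and {\rm ii)} of Theorem~\ref{thm:main}, the sheaf $f_*\Omega^i_{\tilde X}(\log D)$ is reflexive, and
$R^2f_*\bigl(\Omega^{3-i}_{\tilde X}(\log D)(-D)\bigr)=0$.
\end{corollary}

The vanishing of $R^2f_*(\Omega^1_{\tilde X}(\log D)(-D))$ was raised as an open problem in \cite[\S1.2]{Ka2}.

The proof also decides a conjecture on surfaces. It was conjectured in \cite{KTT1} that for $p>5$ every log del Pezzo pair with standard coefficients has a log resolution which lifts to the Witt ring $W(k)$, together with the boundary and the exceptional curves.

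\begin{corollary}\label{cor:lift}
This conjecture is true for $p>13$. It is false for $p=7,11,13$, even with $W_2(k)$ in place of $W(k)$.
\end{corollary}

As in \cite{GKKP} and \cite{Gr}, we use the minimal model program to reduce to a vanishing theorem of Bogomolov--Sommese type on one exceptional surface (Theorem~\ref{thm:BS}). For reduced boundaries such theorems are due to Kawakami \cite{Ka1}, with an inexplicit bound on $p$ in Kodaira dimension zero, and we follow him in using liftings and Hara's vanishing theorem. Our boundary is the different, which is fractional, and this is where the two bounds arise.

First, a coefficient $1-1/m$ with $p\mid m$ behaves like the coefficient $1$. Its effect is controlled by Koll\'ar's gap $1/42$ \cite{Ko94}, which also underlies the bound for quasi-$F$-splitting in \cite{KTT2}. Second, a cusp $y^2=x^p$ with coefficient $1/2$, or an $A_{p-1}$ point on a K3 surface, can obstruct lifting. We show that neither causes the vanishing to fail once $p\ge17$.

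\section{Preliminaries}\label{sec:2}

We follow \cite{Ko13} for singularities of pairs. We use freely the minimal model program and abundance for surfaces \cite{Ta}.

A boundary $\Delta$ is \emph{standard} if its coefficients have the form $1-1/m$ with $m\in\{1,2,\dots,\infty\}$. We write $\Delta^\sharp$ for the boundary obtained by replacing $1-1/m$ by $1$ whenever $p\mid m$.

Let $\omega\neq0$ be a rational $i$-form on a normal variety $Y$ and let $P$ be a prime divisor. Let $\ord_P\omega$ and $v_P(\omega)$ be the orders of $\omega$ along $P$ as a section of $\Omega^i_Y$ and of $\Omega^i_Y(\log P)$, respectively. If the leading term of $\omega$ in $\Omega^i_Y(\log P)$ has nonzero residue, then $\ord_P\omega=v_P(\omega)-1$. Otherwise the two orders agree. For a standard boundary $\Delta$ put
$$\dv_\Delta\omega=\sum_P\min\{v_P(\omega),\ \ord_P\omega+\Delta^\sharp_P\}\,P .$$
Explicitly, let $\Delta_P=1-1/m$. The coefficient of $P$ is $v_P(\omega)-1/m$ if $m$ is finite and prime to $p$ and the leading residue is nonzero. In all other cases it is $v_P(\omega)$.

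We have $\dv_\Delta(u\omega)=\dv u+\dv_\Delta\omega$ for a rational function $u$, and $\dv_\Delta\omega\sim K_Y+\Delta^\sharp$ if $i=\dim Y$. The construction commutes with birational pushforward.

If $S$ is a prime divisor with $v_S(\omega)=0$, then $\omega$ gives a nonzero element in the middle term of
$$0\to\Omega^i_{k(S)}\to\Omega^i_Y(\log S)\otimes k(S)\to\Omega^{i-1}_{k(S)}\to0 .$$
We define $\omega_S$ to be its residue if that is nonzero, and the element itself otherwise. Thus $\omega_S$ is a nonzero rational form on $S$ of degree $i-1$ or $i$.

In the next three lemmas $(Y,\Delta)$ is a $\mathbf Q$-factorial dlt pair of dimension $2$ or $3$ with $\Delta$ standard, $S$ is a component of $\lfloor\Delta\rfloor$, and $(R,\mathfrak m)$ is the local ring of $Y$ at a point $\xi\in S$ of codimension two in $Y$. Put $\Delta_S=\Diff_S(\Delta-S)$. For a divisor $M$ not containing $S$, let $M\cdot S$ be the coefficient of $\xi$ in $M|_S$. If $\dim Y=3$, let $z\in R$ lift a separating element of $k(\xi)/k$. If $\dim Y=2$, omit $z$ throughout.

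\begin{lemma}\label{lem:toric}
On $\Spec R$ the divisor $S$ is regular, and there are a prime divisor $S'\ne S$, integers $r\ge1$ and $b$, and rational functions $t,y$ with the following properties.
\begin{itemize}
\item[{\rm i)}] $\dv t=S+bS'$, $\dv y=rS'$, $S'\cdot S=1/r$, and $r$ kills the class group.
\item[{\rm ii)}] $\Delta=S+(1-1/m)S'$ for some $m$, and $\xi$ has coefficient $1-1/(rm)$ in $\Delta_S$.
\item[{\rm iii)}] $\Spec R$ is essentially \'etale over an affine toric surface with characters $t,y$, times the $z$-line. The toric boundary pulls back to $S+S'$.
\end{itemize}
In particular $\dlog t,\dlog y,dz$ is a basis of $\Omega^1(\log(S+S'))$ in codimension one.
\end{lemma}

\begin{proof}
If a second component of $\lfloor\Delta\rfloor$ contains $\xi$, the pair has normal crossings there, and i), ii) hold with $r=1$, $m=\infty$.

Otherwise the pair is plt at $\xi$. By \cite[3.35, 3.36]{Ko13}, $S$ is regular and the exceptional curves of the minimal resolution form a chain, possibly empty, of projective lines over $k(\xi)$. The first curve meets $S$ transversally in a rational point. The different of $(Y,S)$ is $1-1/r$, where $r$ is the determinant of the chain.

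The singularity is rational. So by \cite{Li} the class group embeds in the discriminant group of the chain, and nef line bundles on the resolution are globally generated. The discriminant group is cyclic of order $r$, generated by the class of $S$. Hence there is a line bundle of degree one on the last curve and zero on the others. A general section gives a prime divisor $S'$ with $S'\cdot S=1/r$. (For the empty chain take any $S'$ transversal to $S$.)

If $\Delta\ne S$, the plt condition gives $(\Delta-S)\cdot S<1/r$. So $\Delta-S$ has just one component, it meets $S$ with multiplicity $1/r$, and we take it as $S'$. In either case $S'$ generates the class group, and i), ii) follow.

Let $Q=\{(j,l)\in\mathbf Z^2: j\ge0,\ jb+lr\ge0\}$, and let $I\subset\mathfrak m$ be the ideal generated by the $t^jy^l$ with $0\ne(j,l)\in Q$. Take $0\neq g\in\mathfrak m$. Put $j=\ord_Sg$ and let $l$ be the order of $(g/t^j)|_S$. Then $0\neq(j,l)\in Q$, and $g-ut^jy^l$ has order $>j$ along $S$ for some unit $u$. Repeating this gives
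$$\mathfrak m\subset I+R(-rS)=I+(t^ry^{-b})=I .$$
So $R$ is unramified over a two-dimensional normal local ring of $k[Q][z]$. It is therefore essentially \'etale over that ring.
\end{proof}

\begin{lemma}[Adjunction]\label{lem:adj}
If $v_S(\omega)=0$, then $\dv_{\Delta_S}\omega_S\ge(\dv_\Delta\omega)|_S$ at $\xi$.
\end{lemma}

\begin{proof}
Write $\omega=\alpha+\dlog t\wedge\beta$, where $\alpha,\beta$ involve only $\dlog y$ and $dz$. Then $\omega_S=\beta|_S$ if this is nonzero, and $\omega_S=\alpha|_S$ otherwise. Let $M$ be the minimum of the divisors of the coefficients of $\omega$, and put $\mu=M\cdot S\in\frac1r\mathbf Z$. Then $v_\xi(\omega_S)\ge\mu$, and $\dv_\Delta\omega$ equals $M$ or $M-\frac1mS'$.

The assertion is now immediate if $m=\infty$ or $p\mid rm$. Otherwise the coefficient of $\xi$ in $\dv_{\Delta_S}\omega_S$ is at least $v_\xi(\omega_S)-1/(rm)$. The only remaining case is therefore
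$$p\nmid rm,\qquad v_\xi(\omega_S)=\mu,\qquad \dv_\Delta\omega=M,$$
and we must show that the leading residue of $\omega_S$ at $\xi$ vanishes.

Some coefficient $g$ of $\omega$ has $\ord_Sg=0$ and $(\dv g-M)\cdot S=0$. Hence $\dv g=M$, and after dividing by $g$ we may assume $M=0$. Since $\dv_\Delta\omega=0$, the residue of $\omega$ along $S'$ is zero. Let $\iota$ denote contraction with $y\partial_y$. That residue is the restriction to $S'$ of
$$r\iota\alpha+b\beta-r\,\dlog t\wedge\iota\beta .$$
As $p\nmid r$, we get $\iota\beta\equiv0$ and $r\iota\alpha\equiv-b\beta$ modulo $\mathfrak m$. In both cases of the definition of $\omega_S$, its residue at $\xi$ vanishes.
\end{proof}

\begin{lemma}\label{lem:H1}
Assume that $\Delta$ is reduced. Let $V$ be obtained from the minimal resolution of $\Spec R$ by blowing up closed points, and let $D_V$ be the reduced inverse image of $\Delta$. Then $H^1(V,\Omega^i_V(\log D_V))=0$ for all $i$.
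\end{lemma}

\begin{proof}
Suppose first that $V$ is toric, as the minimal resolution is. If $\Delta=S+S'$, the sheaf is free. If $\Delta=S$, choose a basis of characters having orders $1$ and $0$ along $S'$. This exhibits the sheaf as a direct sum of copies of $\cO_V$ and $\cO_V(-S')$, where $S'$ also denotes the strict transform. Now $H^1(\cO_V)=0$. Moreover $R\to H^0(V,\cO_{S'})$ is onto because $S'\subset\Spec R$ is regular. Hence $H^1(\cO_V(-S'))=0$.

Next let $\pi:V'\to V$ be the blow-up of a closed point of an arbitrary $V$. The point lies on $D_V$, and the toric case over its local ring gives $R^1\pi_*\Omega^i_{V'}(\log D_{V'})=0$. Also $\pi_*\Omega^i_{V'}(\log D_{V'})=\Omega^i_V(\log D_V)$. We conclude by induction.
\end{proof}

\begin{lemma}\label{lem:curve}
Let $p>5$. Let $S$ be either a smooth projective curve $F$, or a normal surface with a projective fibration $S\to T$ onto a curve, with general fibre $F$. Let $\Delta$ be a standard boundary with $(K_S+\Delta)\cdot F\le0$. Then $\dv_\Delta\sigma\cdot F\le0$ for every nonzero rational form $\sigma$ on $S$.
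\end{lemma}

\begin{proof}
The generic fibre has arithmetic genus at most one, so it is smooth as $p>3$. Horizontal components of $\Delta$ have degree at most $4$, so they meet $F$ transversally.

Suppose a coefficient of $\Delta|_F$ changes in $\Delta^\sharp$. It is then at least $6/7$, and the other coefficients have sum at most $8/7<1/2+2/3$. So there is at most one other point, or there are two, both with coefficient $1/2$. Hence in all cases $(K_S+\Delta^\sharp)\cdot F\le0$. This settles forms of top degree, and the case of functions is trivial.

Let $\sigma$ be a one-form on a surface, and let $\tau$ be a separating element of $k(T)$. If $\sigma\wedge d\tau\neq0$, then $\dv_\Delta\sigma\le\dv(\sigma\wedge d\tau)+\Delta^\sharp$ on the generic fibre. Otherwise $\sigma=u\,d\tau$, and $\dv_\Delta d\tau$ is vertical by smoothness and transversality.
\end{proof}

The next proposition is a version with fractional boundary of extension theorems in \cite{Gr,Ka1}.

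\begin{proposition}\label{prop:surf}
Let $p>5$, let $(S,\Delta)$ be a klt surface pair with $\Delta$ standard, and let $\pi:Z\to S$ be a log resolution. For every nonzero rational form $\sigma$ and every exceptional curve $P$,
$$v_P(\sigma)\ge\ord_P\pi^*\dv_\Delta\sigma .$$
\end{proposition}

\begin{proof}
Give the exceptional curves coefficient one and run the minimal model program over $S$. It contracts all of them. Let $g:(Y,\Delta_Y)\to Y'$ be a step, contracting the curve $P$, and put $N=\dv_{\Delta_Y}\sigma$. Multiplying $\sigma$ by a function does not change $N\cdot P$. So Lemmas~\ref{lem:adj} and~\ref{lem:curve} give $N\cdot P\le0$, that is, $N\ge g^*g_*N$. Compose these inequalities.
\end{proof}

Call a projective surface pair $(S,\Delta)$ \emph{liftable} if there are a resolution $Z\to S$ and a simple normal crossing divisor $D$ on $Z$, containing the exceptional curves and the strict transform of $\Delta$, such that $(Z,D)$ lifts to $W_2(k)$. The obstruction to lifting $(Z,D)$ lies in $H^2(\Theta_Z(-\log D))$.

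Liftability of $(Z,D)$ is preserved if we blow up a point and add the new curve to $D$: one lifts the point inside its stratum. Hence, for a birational morphism $g:S\to S_0$, the pair $(S,\Delta)$ is liftable whenever $(S_0,g_*\Delta)$ is.

\begin{corollary}\label{cor:Hara}
Let $p>5$ and let $(S,\Delta)$ be a liftable projective klt surface pair with $\Delta$ standard. Then $\dv_\Delta\sigma$ is not ample for any nonzero rational one-form $\sigma$.
\end{corollary}

\begin{proof}
Suppose it is ample. Subtracting a small effective exceptional divisor from its pullback, we obtain an ample $\mathbf Q$-divisor $A$ on $Z$ with fractional part supported in $D$. By Proposition~\ref{prop:surf}, $\sigma$ is a section of $\Omega^1_Z(\log D)(-\lceil A\rceil)$. Hara's theorem \cite[Corollary~3.8]{Ha} says that this sheaf has no nonzero section when $(Z,D)$ lifts to $W_2(k)$.
\end{proof}

\section{Lower estimates for the characteristic}\label{sec:3}

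\begin{theorem}\label{thm:examples}
\begin{itemize}
\item[{\rm i)}] For every prime $p\le 13$ there is a hypersurface in $\mathbf A^4_k$ with canonical singularities on which logarithmic extension fails for one-forms.
\item[{\rm ii)}] For every prime $p\le 41$ there is one on which it fails for two-forms.
\end{itemize}
\end{theorem}

\begin{proof}
A logarithmic form on a log resolution of $X$ has $v_P\ge0$ for every divisor $P$ over $X$. Suppose $X$ is weighted homogeneous with coprime positive weights, and let $P$ be the divisor of the weighted blow-up. A nonzero homogeneous form of weight $d$ can be written $t^d(\alpha+\dlog t\wedge\beta)$, with $t$ of weight one and $\alpha,\beta$ forms on $P$. So it has $v_P=d$. It thus suffices to find nonzero forms of negative weight on the smooth locus.

For $p=2,3,5$ take the rational double point $z^2+x^3+y^5=0$, where $z,x,y$ have weights $15,10,6$. Its canonical form has weight one. Contracting it with $\partial_z$, $\partial_x$ or $\partial_y$ respectively (cf.\ \cite{Hi,Gr}) gives a one-form $\eta$ of weight at most $-5$. On the product with a line whose coordinate $w$ has weight one, use $\eta$ and $\eta\wedge dw$.

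For $p\ge7$ let $X$ be the hypersurface $z^2=h(w,u,x)$ of the following table.
$$\begin{array}{cccc}
p& h&\text{weights of }(w,u,x,z)& c\\ \hline
7& x^3+u^7x+w^7&(6,4,14,21)&7/4\\
11& ux^3+u^4x+w^{11}&(2,4,6,11)&11/6\\
13& x^3+u^5x+uw^{13}&(2,4,10,15)&15/8\\
17\le p\le41& x^3+u^7+w^p&(42,6p,14p,21p)&21p/(10p+21)
\end{array}$$
In each row the point $(c,c,c)$ lies in the triangle spanned by the exponents of $h$, and $c<2$.

Let $H=\{h=0\}$. We claim that $(\mathbf A^3,\frac12H)$ is klt. Take a smooth subdivision of the normal fan of the Newton polyhedron of $h$. Every toric divisor has positive log discrepancy because $c<2$. Any two of the monomials of $h$ have a sum which defines a smooth hypersurface in the torus. Hence the strict transform $H'$ has normal crossings with the toric boundary, except possibly on the orbits whose face contains all three monomials.

These orbits make up the chart $\mathbf G_m^2\times\mathbf A^1$ of the weight vector. There $H'$ is the product of a reduced curve with $\mathbf A^1$. In the last row the curve is smooth. In the other rows the monomials have $x$-degrees $3,1,0$. So $h$, $x\partial_xh$ and $(x\partial_x)^2h$ have no common zero in the torus, and the curve has at most double points. Such a curve with coefficient $1/2$ is klt, which proves the claim. The tame double cover $X$ is then klt and Gorenstein, hence canonical.

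The field $\partial_w$ and the Euler field are tangent to $X$. Let $a_u,a_x$ be the weights of $u,x$. Contracting the canonical form $dw\wedge du\wedge dx/z$ with these fields gives the nonzero forms
$$\frac{du\wedge dx}{z},\qquad \frac{a_uu\,dx-a_xx\,du}{z}\quad(\text{the second for }p\le13),$$
which are regular on the smooth locus. In the four rows they have weights $-3$, $-1$, $-1$ and $-p$.
\end{proof}

\begin{proposition}\label{prop:nonlift}
For $p=7,11,13$ let $S$ be $\mathbf P(3,2,7)$, $\mathbf P(1,2,3)$, $\mathbf P(1,2,5)$ respectively, and let $C=\{h=0\}$. Then $(S,\frac12C)$ is a klt log del Pezzo pair which is not liftable.
\end{proposition}

\begin{proof}
The pair is klt by the same toric computation, and $-(K_S+\frac12C)$ has degree $\frac32,\frac12,\frac12$ respectively. Now let $a_u,a_x$ be the weights on $S$, and let $d=\deg C$. The twisted one-form $a_uu\,dx-a_xx\,du$ defines a rational one-form $\sigma$ on $S$. By Euler's relation its product with $dh$ is divisible by $h$, so its leading residue along $C$ is nonzero. Hence
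$$\deg\dv_{C/2}\sigma\ge d/2-a_u-a_x>0 .$$
Apply Corollary~\ref{cor:Hara}.
\end{proof}

\section{Lifting log del Pezzo pairs}\label{sec:4}

We need the following case of \cite[Theorem~1.2]{Ka1}, which rests on \cite{La,ABL}: if $p>5$ and $S_0$ is a projective klt surface with $-K_{S_0}$ ample, then
\begin{equation}\label{eq:K}
H^0\bigl(S_0,(\Omega^1_{S_0}\otimes\cO(K_{S_0}))^{\vee\vee}\bigr)=0 .
\end{equation}

We also record the adjunction formula in the form we use. Let $V\to S$ be a resolution of a klt surface pair, with crepant boundary $\Delta_V$. If $P$ is an exceptional curve with $P^2=-b$ and coefficient $e$ in $\Delta_V$, then
\begin{equation}\label{eq:adj}
(1-e)b=2-(\Delta_V-eP)\cdot P .
\end{equation}

\begin{theorem}\label{thm:lift}
Let $p>13$ and let $(S,\Delta)$ be a projective klt surface pair with $\Delta$ standard. Assume that $-(K_S+\Delta)$ is ample, or that it is positive on the general fibre of a fibration onto a curve. Let $Z\to S$ be a log resolution, and let $D$ be the union of the exceptional curves and the strict transform of $\Delta$. Then $H^2(Z,\Theta_Z(-\log D))=0$.
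\end{theorem}

\begin{proof}
By duality we must show that every $\tau\in H^0(\Omega^1_Z(\log D)\otimes K_Z)$ is zero. Such sections pull back to higher log resolutions.

Suppose $Z$ has a $\mathbf P^1$-fibration whose general fibre $F$ satisfies $D\cdot F\le3$. On $F$ our sheaf is an extension of $\cO(D\cdot F-4)$ by $\cO(-2)$, so $\tau=0$. This covers the fibred case, because the nonzero coefficients of $\Delta$ are at least $1/2$.

From now on $-(K_S+\Delta)$ is ample. Let $\tilde S$ be the minimal resolution of $S$. It is a rational surface, and its crepant boundary $\tilde\Delta$ is effective.

\smallskip
\emph{Step 1. Suppose that a component of $\Delta$ has strict transform $C\subset\tilde S$ with $p_a(C)\ge8$.}

The divisor $-(2K_{\tilde S}+C)$ is big. Contract $\tilde S$ to $\mathbf P^2$ or to a Hirzebruch surface $\mathbf F_n$. Bigness is preserved, and the image $\bar C$ of $C$ is a curve with $p_a(\bar C)\ge8$.

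On $\mathbf P^2$ we would have $\deg\bar C\le5$ and $p_a(\bar C)\le6$. On $\mathbf F_n$ write $\bar C\sim a\Sigma+a'F$, where $\Sigma^2=-n$. Bigness and irreducibility give $a\le3$ and $an\le a'\le2n+3$. If $a=3$, then $n\le3$ and
$$p_a(\bar C)=2a'-3n-2\le n+4\le7 .$$
So $a=2$.

Thus $\tilde S$ has a $\mathbf P^1$-fibration with $(K_{\tilde S}+C)\cdot F=0$. Since $h^0(K_{\tilde S}+C)=p_a(C)\ge8$, the divisor $K_{\tilde S}+C-7F$ is equivalent to an effective vertical divisor. A horizontal exceptional curve $P$ with $P^2=-b$ therefore satisfies $b-2+C\cdot P\ge7$. By \eqref{eq:adj} its coefficient $e$ satisfies
$$0<(1-e)b\le2-\tfrac12\,C\cdot P .$$
Hence $C\cdot P\le3$, $b\ge6$ and $e\ge2/3$. All horizontal components of $D$ now have coefficient at least $1/2$ in $\tilde\Delta$, while $\tilde\Delta\cdot F<2$. So $D\cdot F\le3$ and $\tau=0$.

\smallskip
\emph{Step 2. A partial resolution.}

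Starting from $\tilde S$, blow up points at which the crepant boundary has multiplicity at least one, as long as there are any. The process stops because the pair is klt. We obtain $(V,\Delta_V)$ with $\Delta_V$ effective and of multiplicity less than one everywhere. In particular the strict transform of the support of $\Delta$ is smooth. The exceptional curves of any resolution of $S$ have simple normal crossings. We may assume that $Z$ dominates $V$. Let $D_V$ be the image of $D$.

Call a point of $S$ \emph{special} if $S$ is smooth there and $\Delta=\frac12\{y^2=x^{2n+1}\}$ in formal coordinates, with $n\ge1$. Over such a point $V$ is obtained by $n$ blow-ups. There $D_V$ has normal crossings except for one tangency on the last curve $E_n$. We claim that $D_V$ has normal crossings over all other points. (This is in substance \cite[Theorem~3.10]{KTT2}.)

Suppose that a branch $\gamma$ of $\Delta$ with coefficient $c$ meets an exceptional curve $P$ with multiplicity at least two, and that the coefficient $e$ of $P$ satisfies $c+e<1$. By \eqref{eq:adj},
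$$b/2<(1-e)b\le2-2c\le1 .$$
So $b=1$ and $e=(\Delta_V-eP)\cdot P-1$. It follows that $c=1/2$, that $\gamma\cdot P=2$, and that no other branch of $\Delta$ meets $P$. Also each exceptional curve meeting $P$ has coefficient at most $e$. Contract $P$. Then $\gamma$ acquires a double point, and any exceptional curve which met $P$ satisfies the same hypothesis. Repeating the argument, we see that the image point on $S$ is special.

Suppose next that $\gamma$ passes through the intersection of two exceptional curves with coefficients $e,e'$. If neither is a $(-1)$-curve, \eqref{eq:adj} gives $2e\ge c+e'$ and $2e'\ge c+e$. This contradicts $c+e+e'<1$. If one is a $(-1)$-curve, contracting it puts us in the previous situation, and the image point is again special. The claim follows.

\smallskip
\emph{Step 3. Suppose that the hypothesis of Step 1 fails.}

At each special point we then have $n\le7$, and so $p\nmid 2n+1$. Put $g=y^2-x^{2n+1}$ and write
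$$\tau=g^{-1}(a_1\,dx+a_2\,dy)\otimes(dx\wedge dy).$$
The pole along $g=0$ is logarithmic, so $2ya_1+(2n+1)x^{2n}a_2\in(g)$. This forces $a_1\in(y,x^{2n})$ and $a_2\in(x,y)$. Along $E_n$ the orders of $x$, $y$, $g$ and $dx\wedge dy$ are $1$, $n$, $2n$ and $n$. Thus the logarithmic order of $\tau$ along $E_n$ is at least $(n+1)-2n+n=1$, and $\tau$ has no pole there.

By Step 2, the polar divisor of $\tau$ on $V$ has simple normal crossings. The residue along any of its components $P$ is a nonzero section of $K_V|_P$. Hence $K_V\cdot P\ge0$.

The pair $(V,\Delta_V)$ is klt and $-(K_V+\Delta_V)$ is nef and big. So $V$ has an anticanonical model $\varphi:V\to S_0$, where $S_0$ is klt, $-K_{S_0}$ is ample, and $\varphi^*K_{S_0}-K_V$ is effective and exceptional. Every curve not contracted by $\varphi$ is $K_V$-negative. Therefore $\varphi$ contracts all poles of $\tau$, and $\tau=0$ by \eqref{eq:K}.
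\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lift}]
For $p>13$ the pair $(Z,D)$ lifts formally to $W(k)$ by Theorem~\ref{thm:lift}. The lifting is projective because $H^2(\cO_Z)=0$. The second assertion is Proposition~\ref{prop:nonlift}.
\end{proof}

\section{Vanishing on projective surfaces}\label{sec:5}

We use the following result of Koll\'ar \cite[\S5]{Ko94}; compare \cite[Theorem~5.4]{KTT2} in characteristic $p$.

\medskip
\noindent{\bf Koll\'ar's gap theorem.} {\it In characteristic zero, let $S$ be a projective surface of Picard number one, $\Lambda$ a standard boundary and $C\neq0$ a reduced divisor, such that $(S,\Lambda+\frac{41}{42}C)$ is klt. Then $(S,\Lambda+C)$ is log canonical, and there is no $\lambda\in(\frac{41}{42},1)$ with $K_S+\Lambda+\lambda C\equiv0$.}

\begin{theorem}\label{thm:BS}
Let $(S,\Delta)$ be a projective klt surface pair with $\Delta$ standard and $-(K_S+\Delta)$ pseudo-effective. Let $\sigma$ be a nonzero rational $j$-form. Assume $p>13$, and $p>41$ if $j=2$. Then $\dv_\Delta\sigma$ is not big.
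\end{theorem}

We begin with K3 surfaces. For $p>19$ the next lemma follows from the liftability proved in \cite[\S3]{Ka1}. The new cases are $p=17,19$.

\begin{lemma}\label{lem:K3}
Let $p>13$. Let $S$ be a projective surface with rational double points whose minimal resolution $\pi:Z\to S$ is a K3 surface. Then no nonzero rational one-form $\sigma$ on $S$ has ample divisor.
\end{lemma}

\begin{proof}
Suppose that $\dv\sigma$ is ample, and let $E$ be the exceptional divisor. By Corollary~\ref{cor:Hara} the pair $(Z,E)$ does not lift. By duality there is a nonzero $\eta\in H^0(\Omega^1_Z(\log E))$.

Since $H^0(\Omega^1_Z)=0$ \cite{RS}, residues embed this space in the kernel of the intersection matrix of $E$ over $k$. There are at most $21$ exceptional curves. So $p$ is $17$ or $19$, and $S$ has exactly one point of type $A_{p-1}$. The kernel is spanned by the vector $(1,2,\dots,p-1)$ on that chain. In particular $h^0(\Omega^1_Z(\log E))=1$, and $\eta$ has no zero on the chain.

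Let $G$ be the divisor of $\eta$ on $S$. It is effective and avoids the $A_{p-1}$ point. The two-form $\sigma\wedge\eta$ is a section of $\cO_S(K_S-\dv\sigma)$, so it is zero. Hence $G\sim\dv\sigma$ is ample. By Proposition~\ref{prop:surf}, multiplication by $\eta$ embeds $H^0(S,\cO(G))$ in $H^0(\Omega^1_Z(\log E))$. Thus $h^0(G)=1$.

By Riemann--Roch, every nonzero reduced divisor supported on $\pi^*G$ has negative square. So the components of $\pi^*G$ are $(-2)$-curves whose dual graph is a forest with simple edges. This graph is not negative definite, so it contains an extended Dynkin diagram $\tilde D_n$ or $\tilde E_n$, with $n\ge4$.

Let $F\in\mathrm{NS}(Z)$ be the isotropic class of that diagram. The space $F^\perp/F$ has rank $\rho(Z)-2\le20$. It contains the orthogonal sum of $A_{p-1}$ and the corresponding root lattice of rank $n$. Hence $p=17$, $n=4$ and $\rho(Z)=22$, and $\mathrm{NS}(Z)_{\mathbf Q}$ is the sum of a hyperbolic plane, $D_4$ and $A_{16}$. Its discriminant is $-17$ times a square. But a K3 surface with $\rho=22$ has discriminant $-p^{2\sigma_0}$ for an integer $\sigma_0$ \cite{Ar74}. This is a contradiction.
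\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:BS}]
The case $j=0$ is trivial. Suppose that $L=\dv_\Delta\sigma$ is big.

\smallskip
\emph{Two-forms.} Write $\Delta^\sharp=\Lambda+C$ with $C=\lfloor\Delta^\sharp\rfloor$. Then
\begin{equation}\label{eq:two}
K_S+\Lambda+C\ \text{ is big},\qquad -\bigl(K_S+\Lambda+(1-\tfrac1p)C\bigr)\ \text{ is pseudo-effective}.
\end{equation}
In particular $C\ne0$. Since $1-\frac1p>\frac{41}{42}$, the divisor $K_S+\Lambda+\frac{41}{42}C$ is not pseudo-effective. Run its minimal model program. The conditions \eqref{eq:two} persist, so by Lemma~\ref{lem:curve} the program cannot end with a fibration onto a curve.

We may thus assume that $(S,\Lambda+\frac{41}{42}C)$ is a klt log del Pezzo pair of Picard number one. Then $K_S+\Lambda+\lambda C\equiv0$ for some $\lambda\in[1-\frac1p,1)$.

By Theorem~\ref{thm:lift} a log resolution $(Z,D)$ lifts projectively to $W(k)$. All line bundles on $Z$ lift, so the geometric generic fibre has the same rational N\'eron--Severi space. By Artin's numerical criterion \cite{Ar62}, the lifted exceptional curves contract to rational singularities on a projective surface. The Picard number, the discrepancies and the numerical relation are unchanged. This contradicts Koll\'ar's gap theorem.

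\smallskip
\emph{One-forms, $K_S+\Delta\not\equiv0$.} Now $K_S+\Delta$ is not pseudo-effective, and we run its minimal model program. The divisor $L$ stays big. A fibration onto a curve contradicts Lemma~\ref{lem:curve}. On a surface of Picard number one $L$ is ample, which contradicts Theorem~\ref{thm:lift} and Corollary~\ref{cor:Hara}.

\smallskip
\emph{One-forms, $K_S+\Delta\equiv0$.} Take an effective $L'\sim_{\mathbf Q}L$ and pass to the log canonical model of $(S,\Delta+\varepsilon L')$ for small $\varepsilon>0$. This is crepant for $(S,\Delta)$, so we may assume that $L$ is ample.

We first show that every divisor $P$ on or over $S$ has crepant coefficient at most $1/2$. Suppose not. Extract $P$ if it is exceptional, and lower its coefficient to $1/2$. We obtain a klt pair with standard boundary whose log canonical divisor is not pseudo-effective. It has a birational morphism to a Mori fibre space, which is liftable by Theorem~\ref{thm:lift}. So the new pair is liftable. As its boundary contains $P$, the pair $(S,\Delta)$ is liftable too. This contradicts Corollary~\ref{cor:Hara}.

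In particular all nonzero coefficients of $\Delta$ equal $1/2$. By abundance we can write $p^aN(K_S+\Delta)=\dv g$ with $N$ even and prime to $p$. Let $\nu:S'\to S$ be the normalization in $k(S)(g^{1/N})$. This is a tame cyclic cover, ramified in codimension one exactly along $\Delta$, with index two. Thus $S'$ is klt, $p^aK_{S'}\sim0$, and $\dv\nu^*\sigma=\nu^*L$ is ample. We may therefore assume that $\Delta=0$ and $p^aK_S\sim0$.

On the minimal resolution $Z$ write $K_Z+\sum e_jE_j\equiv0$. We have $e_j\le1/2$ by the argument above, and $p^ae_j\in\mathbf Z$. So $e_j<1/2$. By \eqref{eq:adj} each $E_j$ is of one of two kinds:
\begin{itemize}
\item a $(-3)$-curve, whose neighbours have total coefficient $3e_j-1<e_j$;
\item a $(-2)$-curve, whose neighbours have total coefficient $2e_j$.
\end{itemize}

Start from a $(-3)$-curve $E_1$. Suppose inductively that the neighbours of $E_j$ other than $E_{j-1}$ have total coefficient less than $e_j$. None of them can be a $(-3)$-curve, so each has coefficient at least $e_j/2$. Hence there is at most one, say $E_{j+1}$, and its remaining neighbours have total coefficient $2e_{j+1}-e_j<e_{j+1}$. So every noncanonical point is resolved by a chain with self-intersections $-3,-2,\dots,-2$. If the chain has length $l$, then $e_1=l/(2l+1)$. Therefore $p\mid2l+1$ and $l\ge8$.

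Suppose there are $s\ge1$ such chains. Then $Z$ is birationally ruled, and some $E_j$ is horizontal, so $Z$ is rational. Summing over the chains,
$$10-\rho(Z)=K_Z^2=-\sum\frac{l}{2l+1}.$$
This gives $8s<\rho(Z)<10+s/2$, so $s=1$. But then $K_Z^2$ is not an integer.

Thus $S$ has only rational double points. We have $p^aK_Z\sim0$, and $12K_Z\sim0$ by the classification of surfaces. So $K_Z\sim0$, and $Z$ is abelian or K3. In the first case $S=Z$ has trivial cotangent bundle, which contains no ample line bundle. The second case is excluded by Lemma~\ref{lem:K3}.
\end{proof}

\section{Proof of the main theorem}\label{sec:6}

\begin{theorem}\label{thm:main}
Let $f:\tilde X\to X$ be a log resolution of a three-dimensional log canonical pair $(X,B)$, with reduced exceptional divisor $E$. Put $D=E+f_*^{-1}\lfloor B\rfloor$. Then
$$H^1_E(\tilde X,\Omega^i_{\tilde X}(\log D))=0$$
in each of the following cases:
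\begin{itemize}
\item[{\rm i)}] $i\le 1$ and $p>13$;
\item[{\rm ii)}] $i$ is arbitrary and $p>41$.
\end{itemize}
\end{theorem}

\begin{proof}
Put $\mathcal F=\Omega^i_{\tilde X}(\log D)$. Then $H^1_E(\mathcal F)=H^0(\mathcal F(*E)/\mathcal F)$, where $*E$ allows poles of any order along $E$. In particular we may assume that $X$ is affine.

A class in this group is given by an open covering $\{U_a\}$ of $\tilde X$ and forms $\omega_a\in H^0(U_a,\mathcal F(*E))$ whose differences are sections of $\mathcal F$. For a prime divisor $P$ on $\tilde X$ put
$$n_P=\max\{0,-v_P(\omega_a)\},$$
where $U_a$ is any member of the covering which meets $P$. This number is zero unless $P\subset E$. We must show that it is always zero.

Let $\Gamma=E+f_*^{-1}B$. Since $p>5$, we can run a terminating $(K_{\tilde X}+\Gamma)$-minimal model program over $X$ \cite{HX,Bi,HNT}. Each model $(Y,\Gamma_Y)$ is $\mathbf Q$-factorial and dlt. On the last one $K_Y+\Gamma_Y$ is numerically trivial over $X$, by the negativity lemma. On each model put $N_Y=\sum n_PP$, the sum being over the prime divisors of $Y$.

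\smallskip
\emph{Claim. Let $g:Y\to Y'$ be a divisorial contraction of the program, or the morphism from the last model to $X$. If $N_Y$ is $g$-exceptional, then $N_Y=0$.}
\smallskip

Flips do not change the set of prime divisors. So the claim gives $N_{\tilde X}=0$ by descending induction along the program.

Suppose $N=N_Y\ne0$. Since $g$ is a blow-up, there is an effective Cartier divisor $A$ on $Y$, containing all $g$-exceptional divisors, such that $-A$ is $g$-ample. Let $\lambda>0$ be minimal with $N\le\lambda A$, and let $S$ be a component of $N$ along which equality holds. Then
$$-N|_S=-\lambda A|_S+(\lambda A-N)|_S$$
is big over $g(S)$.

Put $\Delta=\lfloor\Gamma_Y\rfloor$. This is the strict transform of $D$, and it contains $S$. By Lemma~\ref{lem:toric}, $S$ is regular in codimension one and $\Delta_S$ is standard. We tacitly pass to the normalization of $S$. Choose a rational function $u$ with $\ord_Su=n_S$. Since $n_S>0$, the form $\sigma=(u\omega_a)_S$ is the same for all $U_a$ meeting $S$. It is nonzero, of degree $i-1$ or $i$. We show that
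\begin{equation}\label{eq:key}
\dv_{\Delta_S}\sigma\ge(\dv u-N)|_S .
\end{equation}

Let $\xi$ be a point of codimension one of $S$. Take $V\to\Spec\cO_{Y,\xi}$ as in Lemma~\ref{lem:H1}, such that the rational map $V\dashrightarrow\tilde X$ is a morphism. The inverse image of $D$ lies in $D_V$. So the differences $\omega_a-\omega_{a'}$ pull back to a cocycle with values in $\Omega^i_V(\log D_V)$. By Lemma~\ref{lem:H1} this cocycle is a coboundary. Hence there is a single rational form $\omega$ such that each $\omega-\omega_a$ is a section of $\Omega^i_V(\log D_V)$ on the inverse image of $U_a$.

It follows that $v_S(u\omega)=0$, that $(u\omega)_S=\sigma$, and that $\dv_\Delta(u\omega)\ge\dv u-N$ on $\Spec\cO_{Y,\xi}$. Lemma~\ref{lem:adj} now gives \eqref{eq:key} at $\xi$.

So $\dv_{\Delta_S}\sigma$ is big over $g(S)$. On the other hand
$$-(K_S+\Delta_S)=-(K_Y+\Gamma_Y)|_S+(\Gamma_Y-\Delta)|_S$$
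is the sum of a $g$-nef divisor and an effective one. If $g(S)$ is a curve, this contradicts Lemma~\ref{lem:curve}, applied to the Stein factorization of $S\to g(S)$.

If $g(S)$ is a point, then $S$ is projective. Lower the coefficients equal to $1$ in $\Delta_S$ to $1-1/p$. This changes neither $\Delta_S^\sharp$ nor $\dv_{\Delta_S}\sigma$. The new boundary is the different of the plt pair $(Y,S+(1-\frac1p)(\Delta-S))$, so the new pair is klt. Its anti-log-canonical divisor is pseudo-effective, and we obtain a contradiction with Theorem~\ref{thm:BS}. This proves the claim and the theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ext}]
The vanishing of $H^1_E(\mathcal F)$ shows that sections of $\mathcal F$ on the complement of $E$ extend across $E$, over every open subset of $X$. Hence $f_*\mathcal F$ is reflexive.

Let $x\in X$ be a closed point whose fibre has positive dimension. Then $f^{-1}(x)\subset E$. Since $\mathcal F$ is torsion free, $H^1_{f^{-1}(x)}(\mathcal F)$ injects into $H^1_E(\mathcal F)=0$. By local duality this group is dual to the completion at $x$ of $R^2f_*(\mathcal F^\vee\otimes K_{\tilde X})$. Finally $\mathcal F^\vee\otimes K_{\tilde X}\cong\Omega^{3-i}_{\tilde X}(\log D)(-D)$.
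\end{proof}

\begin{thebibliography}{99}

\bibitem{Ar62} M.~Artin, \emph{Some numerical criteria for contractability of curves on algebraic surfaces}, Amer. J. Math. \textbf{84} (1962).

\bibitem{Ar74} M.~Artin, \emph{Supersingular K3 surfaces}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{7} (1974).

\bibitem{ABL} E.~Arvidsson, F.~Bernasconi and J.~Lacini, \emph{On the Kawamata--Viehweg vanishing theorem for log del Pezzo surfaces in positive characteristic}, Compos. Math. \textbf{158} (2022).

\bibitem{Bi} C.~Birkar, \emph{Existence of flips and minimal models for 3-folds in char $p$}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{49} (2016).

\bibitem{Gr} P.~Graf, \emph{Differential forms on log canonical spaces in positive characteristic}, J. Lond. Math. Soc. (2) \textbf{104} (2021).

\bibitem{GKKP} D.~Greb, S.~Kebekus, S.~J.~Kov\'acs and T.~Peternell, \emph{Differential forms on log canonical spaces}, Publ. Math. IH\'ES \textbf{114} (2011).

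\bibitem{HX} C.~D.~Hacon and C.~Xu, \emph{On the three dimensional minimal model program in positive characteristic}, J. Amer. Math. Soc. \textbf{28} (2015).

\bibitem{Ha} N.~Hara, \emph{A characterization of rational singularities in terms of injectivity of Frobenius maps}, Amer. J. Math. \textbf{120} (1998).

\bibitem{HNT} K.~Hashizume, Y.~Nakamura and H.~Tanaka, \emph{Minimal model program for log canonical threefolds in positive characteristic}, Math. Res. Lett. \textbf{27} (2020).

\bibitem{Hi} M.~Hirokado, \emph{Further evaluation of Wahl vanishing theorems for surface singularities in characteristic $p$}, Michigan Math. J. \textbf{68} (2019).

\bibitem{Ka1} T.~Kawakami, \emph{Bogomolov--Sommese vanishing and liftability for surface pairs in positive characteristic}, Adv. Math. \textbf{409} (2022); arXiv:2108.03768.

\bibitem{Ka2} T.~Kawakami, \emph{Local vanishing for $F$-pure threefolds}, arXiv:2604.14760.

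\bibitem{Ka3} T.~Kawakami, \emph{Differential forms on $F$-singularities}, arXiv:2612.29849.

\bibitem{KS} T.~Kawakami and K.~Sato, \emph{Extending one-forms on $F$-regular singularities}, arXiv:2502.17148.

\bibitem{KTT1} T.~Kawakami, T.~Takamatsu, H.~Tanaka, J.~Witaszek, F.~Yobuko and S.~Yoshikawa, \emph{Quasi-$F$-splittings in birational geometry}, arXiv:2208.08016.

\bibitem{KTT2} T.~Kawakami, T.~Takamatsu, H.~Tanaka, J.~Witaszek, F.~Yobuko and S.~Yoshikawa, \emph{Quasi-$F$-splittings in birational geometry II}, arXiv:2302.13235.

\bibitem{Ko94} J.~Koll\'ar, \emph{Log surfaces of general type; some remarks}, in: Classification of algebraic varieties (L'Aquila, 1992), Contemp. Math. \textbf{162}, Amer. Math. Soc., 1994.

\bibitem{Ko13} J.~Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Tracts in Math. \textbf{200}, Cambridge Univ. Press, 2013.

\bibitem{La} J.~Lacini, \emph{On rank one log del Pezzo surfaces in characteristic different from two and three}, Adv. Math. \textbf{442} (2024).

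\bibitem{Li} J.~Lipman, \emph{Rational singularities, with applications to algebraic surfaces and unique factorization}, Publ. Math. IH\'ES \textbf{36} (1969).

\bibitem{RS} A.~N.~Rudakov and I.~R.~Shafarevich, \emph{Inseparable morphisms of algebraic surfaces}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{40} (1976).

\bibitem{Ta} H.~Tanaka, \emph{Minimal models and abundance for positive characteristic log surfaces}, Nagoya Math. J. \textbf{216} (2014).

\bibitem{Wa} J.~M.~Wahl, \emph{Vanishing theorems for resolutions of surface singularities}, Invent. Math. \textbf{31} (1975).

\end{thebibliography}

\end{document}
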